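\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[sc]{mathpazo}
\usepackage{amsmath,amssymb}
\setkomafont{section}{\mdseries\scshape\Large}
\setkomafont{title}{\mdseries\scshape}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\begin{document}
\title{Determination of the infinite products\\
{\Large $(1-x)^{c(1)}(1-x^2)^{c(2)}(1-x^3)^{c(3)}\cdots$}\\
whose series have small coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{§1}
Let $c(1),c(2),\dots$ be integers with $|c(m)|\le R$, and put
\[
F(x)=\prod_{m\ge1}(1-x^m)^{c(m)}=\sum_{m\ge0}a(m)x^m .
\]
In general one can say no more than $\log|a(m)|\le O(\sqrt m)$. When every $c(m)$ is $1$, however, Euler showed that the terms cancel until only the coefficients $0$ and $\pm1$ are left.\footnote{L.~Euler, \emph{Evolutio producti infiniti \dots\ in seriem simplicem}, E541, Opera Omnia (1) 3, 472--479.} We ask which other products cancel in this way.

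Two mechanisms are known. For the first, let $c_0:\Z\to\Z$ be even and periodic, with product $F_0$, and put $x=e^{2\pi iz}$. For a suitable rational $h$, the function $x^hF_0(x)$ is a product of integer powers of eta functions and Siegel functions (Kubert and Lang, \emph{Modular Units}). It is therefore modular of weight $c_0(0)/2$ for a congruence subgroup, and has no zeros or poles in the upper half-plane. We call $c_0$ \emph{modular} if this function is also holomorphic at the cusps. The coefficients of $F_0$ then grow at most polynomially. Euler's product and Jacobi's triple products are of this kind.

The second mechanism is to change the exponents on a very thin set of $m$, which enlarges the coefficients only slightly. We shall prove that there is no third.

\paragraph{§2}
Put $H(N)=\log N+\max_{m\le N}\log|a(m)|$. Throughout, $C$ is a sufficiently large absolute constant.

\medskip\noindent\textbf{Theorem 1.} \emph{Let $c$ be a bounded sequence of integers, and suppose that for all large $m$}
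\begin{equation}\label{hyp}
\log|a(m)|\le m^{1/(\log\log m)^{3C}} .
\end{equation}
\emph{Then there is a modular sequence $c_0$ such that for all large $N$}
\[
\#\{m\le N: c(m)\ne c_0(m)\}\le H(N^B)^B,\qquad B=(\log\log N)^C .
\]
\emph{In particular the count is $N^{o(1)}$. If $a(m)$ grows at most polynomially, the count is at most $\exp((\log\log N)^{C+2})$.}

\medskip\noindent No periodicity or modularity is assumed. The theorem gives an exact criterion, and a converse to the pentagonal number theorem.

\medskip\noindent\textbf{Corollary 2.} \emph{Let $c$ be a bounded sequence of integers and let $0\le\alpha<1$. Then $\log|a(m)|\le\exp((\log m)^{\alpha+o(1)})$ if and only if $c$ differs from some modular sequence at no more than $\exp((\log N)^{\alpha+o(1)})$ places up to $N$.}

\medskip\noindent\textbf{Corollary 3.} \emph{Let $\mathcal A$ be a set of positive integers such that the coefficients of $\prod_{m\in\mathcal A}(1-x^m)$ satisfy \eqref{hyp}. After adding or removing $N^{o(1)}$ elements up to $N$, the set is either empty or a union of residue classes. In the second case its product is, apart from a factor $x^h$, a finite sum of theta series $\sum_n\psi(n)x^{tn^2}$, with $\psi$ periodic and $t$ positive rational.}

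\medskip\noindent The method also applies to finite products.

\medskip\noindent\textbf{Theorem 4.} \emph{If $N$ is large and $1\le s_1<\dots<s_n\le N$, then}
\[
\max_{|x|=1}\prod_{i=1}^n|1-x^{s_i}|\ \ge\ \exp\Bigl(n^{1/(\log\log N)^C}\big/(4\log N)^2\Bigr).
\]

\paragraph{§3}
The earlier classifications known to me start from products that are already modular. Serre (Glasgow Math.\ J.\ 27, 1985) found the lacunary even powers of $\eta$, and Lemke Oliver (Adv.\ Math.\ 241, 2013) found the eta quotients that are theta series. Theorem 1 is closer in form to Szeg\H o's theorem on power series with finitely many different coefficients, and to the idempotent theorems of Helson and Cohen.

Finite products were first studied by Erd\H os and Szekeres (1959). For arbitrary $s_i$, Tang (Proc.\ Amer.\ Math.\ Soc.\ 154, 2026) proved that the maximum is at least $2\sqrt n$. With repetitions allowed, Belov and Konyagin (1996) showed that it can be $\exp(O(\log^4n))$. Bourgain and Chang (arXiv:1509.08411) proved an exponential lower bound for sets of density close to $1$. They also found sets with $n\asymp N$ whose maximum is at most $\exp(n^{1/2+o(1)})$.

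Several ideas below are borrowed. The M\"obius inversion in §5 is the one used for sum-free sets by Bourgain (Israel J.\ Math.\ 97, 1997) and Bedert (arXiv:2502.08624). Testing a positive function against a square, as in \eqref{test}, is a device from Bedert's work on Chowla's cosine problem (arXiv:2509.05260). For that problem see also Jin, Milojevi\'c, Tomon and Zhang (arXiv:2509.03490). In those two papers the sum under study is itself bounded on one side, whereas here only a majorant is available. Rounding an almost integer-valued average to obtain exact periods goes back to Green and Konyagin (Canad.\ J.\ Math.\ 61, 2009) and Green and Sanders (Ann.\ of Math.\ 168, 2008).

The proof has two parts. In §§5--11 we find periods of $c$ on finite ranges. In §§12--17 we show that a single period serves for all ranges.

\paragraph{§4}
Write $e(t)=e^{2\pi it}$. For a function $f$ on $\Z/P$ write
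\[
f(m)=\sum_{\theta\in P^{-1}\Z/\Z}\hat f(\theta)e(\theta m),\qquad
\|f\|_A=\sum_\theta|\hat f(\theta)|,\qquad \|f\|_2^2=\sum_m|f(m)|^2 .
\]
The norm $\|\cdot\|_A$ is submultiplicative. The \emph{spectrum} of $f$ is the support of $\hat f$. For a probability measure $\lambda$ on $\Z/P$ put
\[
\lambda[f](m)=\sum_z\lambda(z)f(m+z),\qquad \tilde\lambda(\theta)=\sum_z\lambda(z)e(\theta z).
\]
The parameter $M$ always exceeds a large absolute constant.

We use three standard results about a finite abelian group. All are in Tao and Vu, \emph{Additive Combinatorics}.
\begin{itemize}
\item \emph{Pl\"unnecke.} If $|S+S'|\le K|S|$, then the $j$-fold sumset of $S'$ has at most $K^j|S|$ elements.
\item \emph{Balog--Szemer\'edi--Gowers.} If $K\ge2$ and $s_1+s_2=s_3+s_4$ has at least $|S_0|^3/K$ solutions in $S_0$, then some $S\subset S_0$ has $|S|\ge K^{-O(1)}|S_0|$ and $|S+S|\le K^{O(1)}|S|$.
\item \emph{Chang.} Let $Y$ have density at least $e^{-h}$, with $h\ge1$. The characters whose mean on $Y$ has modulus at least $\delta$ are combinations, with coefficients $0,\pm1$, of some $O(\delta^{-2}h)$ characters.
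\end{itemize}

\paragraph{§5}
Let $W$ be a large integer and $P=5W$. Let $L\ge\max(M,10\log P)$. We call a real function $f$ on $\Z/P$ \emph{$(M,L)$-controlled} if it has the following two properties.
\begin{itemize}
\item On $[-W,W]$ its values are integers in $[-M,M]$.
\item There is a function $\rho\ge|\hat f|$ such that $D(m)=\sum_\theta\rho(\theta)e(\theta m)$ satisfies
\[
D(0)\le L,\qquad |D(m)|\le M\quad(m\ne0).
\]
\end{itemize}
We show that an upper bound for $|F|$ produces such a function.

Extend $c$ evenly to $\Z$, with $c(0)=0$. Put $r=e^{-1/W}$, and suppose that $\log|F|\le L_0$ on $|x|\le r$, where $L_0\ge\frac14$. With $b(m)=\sum_{k\mid m}c(m/k)/k$ we have
\[
G_k(\theta):=-2\log|F(r^ke(\theta))|=\sum_{m\ne0}b(m)r^{k|m|}e(m\theta).
\]
Let $L_k$ be the maximum of $\log|F|$ on $|x|=r^k$. Then $0\le L_k\le L_0$, and $L_k\ll Rr^k$ for $k>W^2$. Since $G_k\ge-2L_k$, we have $|G_k|\le G_k+4L_k$. M\"obius inversion now gives
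\[
\Bigl|\sum_mc(m)r^{|m|}e(m\theta)\Bigr|=\Bigl|\sum_k\frac{\mu(k)}kG_k(k\theta)\Bigr|
\le\sum_k\frac{G_k(k\theta)+4L_k}k=:U(\theta).
\]
The constant term of $U$ is $O(L_0\log W+R)$. Its coefficient at $m\ne0$ is
\[
r^{|m|}\sum_{k\mid m}\frac{b(m/k)}k\ll R\,r^{|m|}(\log\log9|m|)^2 .
\]

Fix a continuous, piecewise smooth, even function $v$, supported in $[-2,2]$, with $v(t)=e^{|t|}$ for $|t|\le1$. Its Fourier transform $\hat v$ is integrable. The function $f(m)=c(m)r^{|m|}v(m/W)$, read modulo $P$, equals $c$ on $[-W,W]$. Its transform is majorized by
\[
\rho(\theta)=\frac1P\int|\hat v(\xi)|\,U(\theta+\xi/W)\,d\xi .
\]
The corresponding $D(m)$ is the sum of the coefficients of $U$ over the class of $m$ modulo $P$, each multiplied by a bounded factor. Hence $D(0)\ll_RL_0\log W$, and $D(m)\ll R(\log\log W)^2$ for $m\neq0$.

If $c_0$ is a fixed periodic sequence, then $c_0(m)$ times a smooth cutoff at scale $W$ has bounded norm $\|\cdot\|_A$, so it may be subtracted. We conclude that, \emph{for large $W$, each of $c$ and $c-c_0$ agrees on $[-W,W]$ with an $(M,L)$-controlled function, where}
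\begin{equation}\label{ML}
M=(\log\log W)^3,\qquad L=L_0(\log W)^2 .
\end{equation}
Under \eqref{hyp} we may take $L_0=3H(W^3)$, because the terms of the series with $m>W^3$ are negligible.

\paragraph{§6}
To use the bound on $D$, let $\omega$ be a probability measure on the frequencies, and put
\[
\kappa_\omega(m)=\frac1P\Bigl|\sum_s\sqrt{\omega(s)}\,e(sm)\Bigr|^2,\qquad
w_\omega(\theta)=\sum_s\sqrt{\omega(s)\omega(s+\theta)} .
\]
Then $\kappa_\omega$ is a probability measure on $\Z/P$, with $\tilde\kappa_\omega=w_\omega$ and $\kappa_\omega(0)\le|\operatorname{supp}\omega|/P$. Therefore
\begin{equation}\label{test}
\sum_\theta\rho(\theta)w_\omega(\theta)=\sum_m\kappa_\omega(m)D(m)\le M+L\,|\operatorname{supp}\omega|/P .
\end{equation}
By Cauchy--Schwarz, $w_{\omega*\omega'}\ge w_\omega$. Repeated convolution increases $w_\omega$ at a definite rate.

\medskip\noindent\textbf{Lemma A.} \emph{For $0<\tau<\frac12$ there is $k\le\tau^{-O(1)}$ such that, for all $\omega$ and $\theta$, with $w=w_\omega(\theta)$,}
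\[
w_{\omega^{*k}}(\theta)\ge\frac w{200\tau}\quad\text{if }w<\tau,\qquad\quad
w_{\omega^{*k}}(\theta)\ge1-\tau\quad\text{if }w\ge\tau .
\]

\noindent\emph{Proof.} After replacing $\theta$ by $-\theta$ if necessary, the set $Z=\{s:0<\omega(s+\theta)\le\omega(s)\}$ carries at least half of the sum defining $w$. Also $\omega(Z+\theta)\le w$. On $Z$ put $q(s)=\sqrt{\omega(s+\theta)/\omega(s)}$.

Let $s_1,\dots,s_k$ be independent with law $\omega$. Call an index $i$ admissible if $s_i\in Z$ and no other $s_j$ lies in $Z+\theta$. Replacing an admissible $s_i$ by $s_i+\theta$ multiplies the probability of the tuple by $q(s_i)^2$. The new tuple determines both $i$ and the old tuple. Hence
\[
\omega^{*k}(t+\theta)\ge\mathbb E\Bigl[1_{s_1+\dots+s_k=t}\sum_{i\text{ admissible}}q(s_i)^2\Bigr].
\]
Two applications of Cauchy--Schwarz give
\[
w_{\omega^{*k}}(\theta)\ge k^{-1/2}\,\mathbb E\sum_{i\text{ admissible}}q(s_i)\ge\sqrt k\,\frac w2\,(1-w)^{k-1}.
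\]
For $k=200$ and $w\le1/200$ this is at least $2w$. Iterating $\lceil\log_2(1/\tau)\rceil$ times, we reach at least $\min(w/\tau,1/200)$. This proves the first assertion, and reduces the second to the case $w\ge1/200$.

In that case $p=\sum_s\min(\omega(s),\omega(s+\theta))$ is at least $w^2/2$. The measure $\omega$ dominates $p\,\omega'*\frac12(\delta_0+\delta_\theta)$ for some probability measure $\omega'$. Thus $\omega^{*k}$ is a mixture of measures having the factor $(\frac12(\delta_0+\delta_\theta))^{*j}$, where $j$ is binomial with mean $kp$. Its total variation distance from its translate by $\theta$ is therefore $O((kp)^{-1/2})$. This distance is at least $1-w_{\omega^{*k}}(\theta)$, so $k=O(\tau^{-2})$ suffices. \hfill$\square$

\paragraph{§7}
The next lemma will be used twice. Let $\lambda$ be a probability measure on a finite cyclic group, and $\mathcal X$ a subset of the group. Suppose that $f(m+z)$ is an integer in $[-M,M]$ whenever $m\in\mathcal X$ and $\lambda(z)>0$. A \emph{descendant} of $\lambda$ is a measure obtained from $\lambda$ by conditioning at most $M^3$ times on events $\{z:f(m+z)=a\}$ with $m\in\mathcal X$. Each event must have conditional probability at least $M^{-4}$.

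\medskip\noindent\textbf{Lemma B.} \emph{Suppose that $\|g\|_A\le3M$, and that $|\lambda'[f-g]|\le\frac1{16}$ on $\mathcal X$ for every descendant $\lambda'$. Then there is a descendant $\lambda'$ such that $\lambda'[f]$ is within $\frac14$ of an integer at every point of $\mathcal X$.}

\medskip\noindent\emph{Proof.} Put $\Phi(\lambda)=\sum_\theta|\hat g(\theta)||\tilde\lambda(\theta)|^2$, so that $0\le\Phi\le3M$. Suppose that $\lambda[f](m)$ is not within $\frac14$ of an integer. Split $\lambda=\sum p_a\lambda_a$ according to the value $a$ of $f(m+z)$. If $p_a\ge M^{-4}$, then $|\lambda_a[g](m)-\lambda[g](m)|\ge\frac18$, and Cauchy--Schwarz gives
\[
\sum_\theta|\hat g(\theta)||\tilde\lambda_a(\theta)-\tilde\lambda(\theta)|^2\ge\frac1{192M}.
\]
The other values of $a$ have total probability at most $3M^{-3}$. Hence
\[
\sum_ap_a\Phi(\lambda_a)=\Phi(\lambda)+\sum_ap_a\sum_\theta|\hat g||\tilde\lambda_a-\tilde\lambda|^2\ge\Phi(\lambda)+\frac1{200M}.
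\]
Those other values contribute at most $9M^{-2}$ to the left side. So some $a$ with $p_a\ge M^{-4}$ has $\Phi(\lambda_a)\ge\Phi(\lambda)+1/(300M)$. Replace $\lambda$ by $\lambda_a$ and repeat. The process ends within $900M^2$ steps. \hfill$\square$

\paragraph{§8}
We can now show that a controlled function has periods. For $1000\le\ell\le W$ put
\[
I_\ell=\{j/P:\ |j|\le100\lceil P/\ell\rceil\}.
\]

\noindent\textbf{Proposition C.} \emph{There is an absolute constant $C_0$ with the following property. Let $f$ be $(M,L)$-controlled, and let $K\ge L$ and $N\le W/2$. Let $u\ne0$ have spectrum in a set $S$ with}
\[
|S+(S\cup I_\ell)|\le K|S|,\qquad |S|\le PK^{-M^{C_0}} .
\]
\emph{Then there is an integer $y$, $1\le y\le\ell$, such that every multiple $t$ of $y$ with $|t|\le W-N$ satisfies}
\[
\sum_{\substack{1\le z\le N\\ f(z+t)\ne f(z)}}|u(z)|^2\le\frac{\|u\|_2^2}K .
\]

\noindent For the proof put $\Lambda=K^{M^5}$ and $\tau=M^{-3}$, and take $k$ from Lemma A. Call $\omega$ \emph{small} if its support lies in $S+T$ for some set $T$ of at most $\Lambda^6$ frequencies.

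Let $\Omega$ be the convolution of the uniform measure on $I_\ell$ with at most $J=(300M+1)k$ small measures. Since $J\le M^{O(1)}$, Pl\"unnecke's inequality gives, for $C_0$ large,
\[
|\operatorname{supp}\Omega|\le K^{J+1}\Lambda^{6J}|S|\le\frac P{100L}.
\]
By \eqref{test}, every such $\Omega$ satisfies
\begin{equation}\label{cap}
\sum_\theta\rho(\theta)w_\Omega(\theta)\le2M,\qquad \kappa_\Omega(0)\le\frac1{100}.
\end{equation}

\paragraph{§9}
Next we choose a set $\Gamma$ of frequencies, starting from the empty set. If there is a small $\omega$ for which $\{w_\omega\ge\tau\}\setminus\Gamma$ has $\rho$-mass greater than $1/100$, adjoin this set to $\Gamma$, and repeat.

Suppose that $\omega_1,\dots,\omega_j$ have been used, with $j\le300M+1$. Let $\Omega$ be the convolution of the uniform measure on $I_\ell$ with $\omega_1^{*k},\dots,\omega_j^{*k}$. By Lemma A, $w_\Omega\ge1-\tau$ on $\Gamma$. So \eqref{cap} shows that $\Gamma$ has $\rho$-mass at most $3M$. The process therefore stops after at most $300M$ steps. From now on $\Gamma$ and $\Omega$ have their final values, and
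\[
g(m)=\sum_{\theta\in\Gamma}\hat f(\theta)e(\theta m),\qquad\|g\|_A\le3M .
\]
For any small $\omega$, the first assertion of Lemma A and \eqref{cap} give $\sum_{w_\omega<\tau}\rho\,w_\omega\le400\tau M$. Together with the stopping rule, this yields
\begin{equation}\label{rest}
\sum_{\theta\notin\Gamma}\rho(\theta)w_\omega(\theta)\le\frac2{100}.
\end{equation}

Now choose $y$ at random with law $\kappa_\Omega$, represented by an integer with $|y|\le P/2$. For $\theta\in\Gamma$ we have $\mathbb E|1-e(\theta y)|^2=2(1-w_\Omega(\theta))\le2\tau$. Hence the expectation of $\sum_{\theta\in\Gamma}\rho(\theta)|1-e(\theta y)|$ is at most $3M\sqrt{2\tau}\le1/200$. With probability at least $\frac12$ this sum is at most $1/100$.

The factor coming from $I_\ell$ gives $w_\Omega(j/P)\ge0.995$ for $|j|\le\lceil P/\ell\rceil$. The average of $e(jy/P)$ over these $j$ has modulus at most $\frac14$ when $|y|>\ell$. So $|y|>\ell$ has probability less than $1/100$. By \eqref{cap}, $y=0$ has probability at most $1/100$. After a change of sign we obtain $1\le y\le\ell$ with
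\begin{equation}\label{per}
|g(m+y)-g(m)|\le\frac1{100}\quad\text{for all }m .
\end{equation}

\paragraph{§10}
It remains to pass from $g$ to $f$. Let $Y\subset[1,N]$ satisfy
\begin{equation}\label{cheap}
\|1_Y\|_A\le\Lambda,\qquad\sum_{z\in Y}|u(z)|^2\ge\|u\|_2^2/\Lambda,
\end{equation}
and let $\lambda_Y$ be the probability measure proportional to $|u|^21_Y$.

Sample $\lfloor\Lambda^6\rfloor$ frequencies of $1_Y$ independently, with probabilities proportional to the moduli of its Fourier coefficients (Maurey's method). This gives a random trigonometric polynomial $p$ with $\mathbb E|1_Y(z)-p(z)|^2\le2\Lambda^{-4}$ for each $z$. For some choice, $h=up$ therefore satisfies
\[
\|h-u1_Y\|_2\le2\Lambda^{-3/2}\|u1_Y\|_2 .
\]
The probability measure $\lambda=|h|^2/\|h\|_2^2$ is then within $8\Lambda^{-3/2}$ of $\lambda_Y$ in $\ell^1$. The measure $\omega$ proportional to $|\hat h|^2$ is small, and $|\tilde\lambda|\le w_\omega$. Since $|f-g|\le L$, inequality \eqref{rest} gives
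\begin{equation}\label{close}
|\lambda_Y[f-g](m)|\le\frac3{100}\quad\text{for all }m .
\end{equation}

Suppose that the conclusion of Proposition C fails for some $t$. Then there are integers $a\ne a'$ such that
\[
Y_0=\{1\le z\le N:\ f(z)=a,\ f(z+t)=a'\}
\]
carries at least the fraction $1/(9M^2K)$ of $\|u\|_2^2$. Take $\mathcal X=[-(W-N),W-N]$.

On $[-W,W]$ the indicator of any value of $f$ is a Lagrange polynomial in $f$, of norm at most $(2L)^{2M}$. The interval $[1,N]$ has an indicator of norm at most $L$. Every descendant of $\lambda_{Y_0}$ is therefore of the form $\lambda_Y$ with $Y$ satisfying \eqref{cheap}.

By \eqref{close} and Lemma B, there is such a $Y\subset Y_0$ for which $\lambda_Y[f]$ is within $\frac14$ of an integer throughout $\mathcal X$. By \eqref{per} and \eqref{close}, $\lambda_Y[f]$ changes by at most $7/100$ under a shift by $y$. So the nearest integer is the same at $0$ and at $t$. But $\lambda_Y[f](0)=a$ and $\lambda_Y[f](t)=a'$. This contradiction proves Proposition C.

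\paragraph{§11}
One consequence is that a controlled function with many nonzero values cannot die out.

\medskip\noindent\textbf{Lemma D.} \emph{There is an absolute constant $C_2$ with the following property. Let $f$ be $(M,L)$-controlled and let $N^3\le W$. If $f$ has $n\ge L^{M^{C_2}}$ nonzero values on $[1,N]$, then it has at least $W/(4N^2)$ nonzero values on $[1,W]$.}

\medskip\noindent\emph{Proof.} Let $\chi$ be the indicator of those $n$ points. As in §10, $\|\chi\|_A\le L_1:=L^{3M}$. Put $S_0=\{\theta:|\hat\chi(\theta)|\ge n/(2L_1P)\}$. We have $\sum|\hat\chi|^2=n/P$, and the frequencies outside $S_0$ contribute at most half of this. Since $|\hat\chi|\le n/P$, it follows that
\[
\sum_{\theta\in S_0}|\hat\chi(\theta)|\ge\frac12,\qquad\frac P{2n}\le|S_0|\le\frac{2L_1^2P}n .
\]
For $S\subset S_0$ put
\[
u_S(z)=\sum_{\theta\in S}\frac{\hat\chi(\theta)}{|\hat\chi(\theta)|}e(\theta z),\qquad\text{so that}\qquad
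\sum_z\chi(z)\overline{u_S(z)}=P\sum_{\theta\in S}|\hat\chi(\theta)| .
\]
H\"older's inequality gives $(P/2)^4\le n^3\sum_z|u_{S_0}(z)|^4$. Hence $s_1+s_2=s_3+s_4$ has at least $(P/n)^3/16\ge|S_0|^3/(128L_1^6)$ solutions in $S_0$. By Balog--Szemer\'edi--Gowers there is $S\subset S_0$ with $|S|\ge L_1^{-O(1)}P/n$ and $|S+S|\le L_1^{O(1)}|S|$. For $u=u_S$ we have $\|u\|_2^2=P|S|$, and Cauchy--Schwarz gives
\[
\sum_z\chi(z)|u(z)|^2\ge\frac{|S|^2n}{4L_1^2}\ge L_1^{-O(1)}\|u\|_2^2 .
\]

Take $\ell=10^4NL_1$, which is at most $N^2$ because $N\ge n$. We have $|\hat\chi(\theta+\xi)-\hat\chi(\theta)|\le2\pi N|\xi|n/P$, so $|\hat\chi|\ge n/(4L_1P)$ on $S+I_\ell$. Therefore $|S+I_\ell|\le4L_1^2P/n\le L_1^{O(1)}|S|$.

For $C_2$ large, Proposition C now applies with $K$ a sufficiently large fixed power of $L_1$. It gives $y\le N^2$ such that, for each multiple $t$ of $y$ in $[0,W-N]$, some $z\in[1,N]$ has $f(z+t)=f(z)\ne0$. Let $t$ run through the multiples of $y\lceil N/y\rceil\le2N^2$. The points $z+t$ obtained are distinct, and there are at least $W/(4N^2)$ of them. \hfill$\square$

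\medskip
Theorem 4 follows at once. Let $c$ be the indicator of $\{s_1,\dots,s_n\}$ and take $W=N^4$. Let $L_0$ be the logarithm of the maximum, which is at least $\frac12\log2$ by Parseval's identity. The conclusion of Lemma D is false here, because $c$ vanishes beyond $N$. Hence $n<L^{M^{C_2}}$, with $M$ and $L$ as in \eqref{ML}. This is the required bound.

\section*{Investigation of the same product over all ranges}

\paragraph{§12}
From now on we assume \eqref{hyp}, and implied constants may depend on $c$. Let $N$ be large. Apply Proposition C to $c$ with
\[
W=N^4,\qquad\ell=N,\qquad S=I_N,\qquad K=N^{1/(2M^{C_0})},\qquad u(z)=\sum_{|j|\le P/(10N)}e(jz/P).
\]
Here $L\le K$ by \eqref{hyp} and \eqref{ML}. Also $|S|\le300P/N$, and $|u|^2\ge\|u\|_2^2/(20N)$ on $[1,N]$. We obtain $y\le N$ such that, for each multiple $t$ of $y$ with $|t|\le W-N$, the equality $c(z+t)=c(z)$ fails for at most $20N/K$ values $z\in[1,N]$.

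Put $N_1=y\lfloor N/y\rfloor\ge N/2$. Let $\gamma_N$ be the function of period $N_1$ that agrees with $c$ on $[1,N_1]$. With $C_1=3C_0+1$ and $\varepsilon(N)=N^{-1/(\log\log N)^{C_1}}$, we have
\begin{equation}\label{approx}
\#\{|m|\le X:\ c(m)\ne\gamma_N(m)\}\ll X\varepsilon(N)\qquad(N\le X\le N^4/2).
\end{equation}

Regard the $\gamma_N$ as functions on the profinite completion $\widehat\Z$, with its Haar probability measure. If $N\le N'\le N^2$, then $\gamma_N$ and $\gamma_{N'}$ have a common period at most $N^3$. Taking for $X$ a multiple of this period in $[N^4/4,N^4/2]$, we get $\|\gamma_N-\gamma_{N'}\|_{L^1}\ll\varepsilon(N)$. Since $\varepsilon(N^2)\le\varepsilon(N)/2$, the $\gamma_N$ converge in $L^1$. The limit $\gamma$ is integer-valued, $|\gamma|\le R$, and
\begin{equation}\label{rate}
\|\gamma-\gamma_N\|_{L^1}\ll\varepsilon(N).
\end{equation}
Our task is to show that $\gamma$ is periodic.

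\paragraph{§13}
Let $\nu(\theta)$, for $\theta\in\Q/\Z$, be the Fourier coefficients of $\gamma$. By \eqref{approx} and \eqref{rate} with $N=\lceil X^{1/3}\rceil$, the mean of $c(m)e(-\theta m)$ over $|m|\le X$ tends to $\nu(\theta)$. So $\nu$ is real and even. By Abel summation and dominated convergence,
\begin{equation}\label{beta}
\beta(\theta):=\sum_{k\ge1}\frac{\nu(k\theta)}{k^2}=-\lim_{X\to\infty}\frac{\log|F(e^{-1/X}e(\theta))|}X\ \ge0 .
\end{equation}
The inequality holds because $\log|F|\le3H(X^3)=o(X)$ on that circle. Conversely, $\nu(\theta)=\sum_k\mu(k)\beta(k\theta)/k^2$.

Write $\Theta_d=d^{-1}\Z/\Z$, and let $E_d\gamma$ be the average of $\gamma$ over residue classes modulo $d$. Put
\[
A(d)=\sum_{\theta\in\Theta_d}|\nu(\theta)|=\|E_d\gamma\|_A,\qquad
\Pi(d)=\sum_{k\ge1}\frac{(k,d)}{k^2}\ll\log\log9d .
\]
Multiplication by $k$ maps $\Theta_d$ onto $\Theta_{d/(k,d)}$, with fibres of size $(k,d)$. The sum of $\nu$ over any $\Theta_{d}$ is $E_d\gamma(0)$, which has modulus at most $R$. Hence $\sum_{\Theta_d}\beta\le R\,\Pi(d)$. Since $\beta\ge0$, the inversion formula gives
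\begin{equation}\label{Ad}
A(d)\le R\,\Pi(d)^2\ll(\log\log9d)^2 .
\end{equation}

\paragraph{§14}
We construct a chain of moduli $d_n$, each dividing the next. Start with $d_{n_0}=1$ for a large $n_0$. For $n>n_0$ put $M=(\log n)^3$, and begin with $d^-=d_{n-1}$. As long as there is $k\le\exp(M^7)$ with
\[
A\bigl(d^-(n!)^nk\bigr)-A(d^-)>n^{-1/2},
\]
replace $d^-$ by $d^-(n!)^nk$. When this is no longer possible, call the last value $d_n^-$, and put $d_n=d_n^-(n!)^n$.

Each replacement increases $\log d^-$ by at most $n^3$. By induction on $n$, we have $\log d^-\le n^6$ during the first $n$ replacements. There \eqref{Ad} gives $A(d^-)\le M$. So there are at most $M\sqrt n<n$ replacements, and the construction has these three properties:
\begin{itemize}
\item[(i)] $\log d_n\le n^6$;
\item[(ii)] $A(d_nk)-A(d_n^-)\le n^{-1/2}$ for all $k\le\exp(M^7)$;
\item[(iii)] at most $n^{2/3}$ primes greater than $n$ divide $d_{n+1}/d_n$.
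\end{itemize}

\paragraph{§15}
We claim that \emph{every value of $E_{d_n}\gamma$ is within $O(1/n)$ of an integer.}

Write $d=d_n$ and take $N=\lceil\exp(\log^2d)\rceil$. Let $Q$ be $d$ times the period of $\gamma_N$. On $\Z/Q$ put $f=\gamma_N$ and $g=E_Q\gamma$. By \eqref{rate}, the mean of $|f-g|$ is at most $d^{-10}$. By \eqref{Ad} and (i), $\|g\|_A\le M$.

Fix a class $z_0$ modulo $d$, and let $a$ be a value that $f$ takes on at least the fraction $1/n$ of this class. Let $\lambda$ be uniform on the points of the class where $f=a$, and let $\mathcal X=\Z/Q$. Every descendant $\lambda'$ of $\lambda$ is uniform on a subset of the class of relative density at least $\exp(-M^4)\ge1/d$. Hence $|\lambda'[f-g]|\le d^{-8}$ everywhere. By Lemma B we can choose $\lambda'$ so that $\lambda'[f]$ is everywhere within $\frac14$ of an integer. Note that $\lambda'[f](0)=a$.

Apply Chang's lemma in the group $d\Z/Q\Z$. The frequencies $\theta$ with $|\tilde\lambda'(\theta)|\ge1/(20M)$ restrict to combinations, with coefficients $0,\pm1$, of $r\ll M^6$ characters $\theta_1,\dots,\theta_r$. Consider those $t\in d\Z/Q\Z$ for which every $\theta_it$ is within $1/(1000Mr)$ of an integer. By the pigeonhole principle they have relative density at least $\exp(-M^7)$. They therefore generate a subgroup $dk\Z/Q\Z$ with $k\le\exp(M^7)$.

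A shift by any such $t$ changes $\lambda'[g]$ by at most $2\pi/1000+2/20$. So it preserves the integer nearest to $\lambda'[f]$. That integer is thus equal to $a$ on the whole subgroup.

Averaging over the subgroup, we find that $\lambda'[E_{dk}\gamma](0)$ is within $\frac14+d^{-8}$ of $a$. By (ii), the same number is within $n^{-1/2}$ of $E_d\gamma(z_0)$. Hence $|a-E_d\gamma(z_0)|<\frac12$, and $a$ is unique. So $f$ is constant on the class outside a fraction $O(1/n)$ of it. The claim follows.

\paragraph{§16}
Now we compare $d=d_n$ with $d'=d_{n+1}$. Put $\Delta=E_{d'}\gamma-E_d\gamma$. Its Fourier coefficients $\nu'$ equal $\nu$ on $\Theta_{d'}\setminus\Theta_d$ and vanish elsewhere. Put $\beta'(\theta)=\sum_k\nu'(k\theta)/k^2$. Then $\beta'=0$ on $\Theta_d$. Since $\beta\ge0$, the sum of the negative parts of $\beta'$ over $\Theta_{d'}$ is at most
\[
\sigma=\sum_{\theta\in\Theta_{d'}\setminus\Theta_d}\ \sum_{k:\ k\theta\in\Theta_d}\frac{|\nu(k\theta)|}{k^2}.
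\]

For given $k$ and $\xi=k\theta$ there are at most $(k,d')$ choices of $\theta$, and $\Pi(d')\ll\log n$. By (ii), the terms with $\xi\notin\Theta_{d_n^-}$ contribute at most $\Pi(d')n^{-1/2}$.

Suppose instead that $\xi\in\Theta_{d_n^-}$. Some prime $q\mid d'/d$ divides the denominator of $\theta$ to a higher power than it divides $d$. Then $q\mid k$, and even $q^n\mid k$ if $q\le n$. The sum of $(k,d')/k^2$ over the multiples $k$ of $q^j$ is at most $q^{-j}\Pi(d')$. By (iii), these terms contribute $O(M\,\Pi(d')\,n^{-1/3})$. Altogether
\[
\sigma\le n^{-1/4}\quad\text{for large }n .
\]

Sum the formula $\nu'(\theta)=\sum_k\mu(k)\beta'(k\theta)/k^2$ over $\Theta_{d'}$. This gives
\[
\Delta(0)=\sum_{\xi\in\Theta_{d'}}\psi(\xi)\beta'(\xi),\qquad
\psi(\xi)=\prod_{q\nmid d'}\Bigl(1-\frac1{q^2}\Bigr)\prod_{\substack{q\mid d'\\ \xi\in q\Theta_{d'}}}\Bigl(1-\frac1q\Bigr),
\]
where $q$ runs over primes. We have $1/\log n\ll\psi\le1$. Two inequalities follow:
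\begin{equation}\label{two}
\Delta(0)\ge-\sigma,\qquad
\max|\Delta|\le\Pi(d')\sum_{\xi\in\Theta_{d'}}|\beta'(\xi)|\ll(\log n)^2\bigl(|\Delta(0)|+\sigma\bigr).
\end{equation}

By §15 and the first inequality, the integer nearest to $E_{d_n}\gamma(0)$ is nondecreasing for large $n$. It is bounded by $R$, so it is eventually constant. Then §15 gives $\Delta(0)\ll1/n$, and the second inequality gives $\max|\Delta|\to0$.

By §15 once more, the function obtained by rounding $E_{d_n}\gamma$ is independent of $n$ for large $n$. Call it $c_0$. Since $n!\mid d_n$, the averages $E_{d_n}\gamma$ tend to $\gamma$ in $L^1$. \emph{Hence $\gamma$ equals the periodic function $c_0$ almost everywhere.}

\paragraph{§17}
The function $c_0$ is even, because $\nu$ is. Formula \eqref{beta} holds for its product $F_0$ with the same $\beta$. For $F_0$, the limit there is a positive multiple of the order of $x^hF_0$ at the cusp $\theta$. Every cusp is equivalent to a finite rational one. So all these orders are nonnegative, and $c_0$ is modular.

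It remains to count the places where $c\ne c_0$. Let $N$ be large, and put $W=\lceil N^{(\log\log N)^{C_1+1}}\rceil$. Apply \eqref{approx} and \eqref{rate} with $\lceil W^{1/3}\rceil$ in place of $N$. They show that
\[
\#\{m\le W:\ c(m)\ne c_0(m)\}\ll W\varepsilon\bigl(\lceil W^{1/3}\rceil\bigr)\le WN^{-3}.
\]
By §5, the sequence $c-c_0$ agrees on $[-W,W]$ with a controlled function, and the conclusion of Lemma D fails for that function. Hence
\[
\#\{m\le N:\ c(m)\ne c_0(m)\}<\bigl(3H(W^3)\log^2W\bigr)^{(\log\log W)^{3C_2}}\le H(N^B)^B
\]
if $C$ is large enough. The last two assertions of Theorem 1 follow by inserting the bounds for $H$. This completes the proof.

\paragraph{§18}
One direction of Corollary 2 is contained in Theorem 1. For the other, let $c$ differ from a modular $c_0$ exactly on a set $\mathcal E$. On $|x|=e^{-1/m}$ we have $\log|F_0|\le O(\log m)$. Each altered factor of index at most $m^2$ changes $\log|F|$ by $O(\log m)$, and the remaining altered factors together change it by $O(1)$. Cauchy's estimate gives
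\[
\log|a(m)|\le O\bigl((1+|\mathcal E\cap[1,m^2]|)\log m\bigr),
\]
as required.

In Corollary 3 the sequence $c_0$ takes only the values $0$ and $1$. So the holomorphic form $x^hF_0$ has weight $0$ or $\frac12$. In weight $0$ it is constant, and $c_0=0$. In weight $\frac12$ we use the theorem of Serre and Stark (Lecture Notes in Math.\ 627, 1977): every holomorphic modular form of weight $\frac12$ for a congruence subgroup is a finite sum of unary theta series.

\paragraph{§19}
None of the three hypotheses of Theorem 1 can be dropped. The exponents must be integers: with Euler's totient $\varphi$, the bounded exponents $c(m)=\varphi(m)/m$ give $F(x)=\exp(-x/(1-x))$, which is bounded in the unit disc. They must be bounded: the product $\prod_{j\ge0}\prod_{m\ge1}(1-x^{2^jm})$ has $\log|a(m)|\le O(\log^2m)$, although its exponents agree with no periodic sequence outside a set of density zero.

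Finally, some condition like \eqref{hyp} is needed. Keep each factor of Euler's product independently with probability $\frac12$. The usual large deviation estimate gives, almost surely, $\log|F|\le X^{1/2+o(1)}$ on $|x|=e^{-1/X}$. Hence $\log|a(m)|\le m^{1/3+o(1)}$ for a sequence that is far from periodic.

I have not proved that \eqref{hyp} can be weakened to $\log|a(m)|\le m^\delta$ with a fixed $\delta>0$, nor that the dependence on $N$ can be removed from Theorem 4.
\end{document}
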